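\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\mathcal M}
\newcommand{\cst}{{\rm const}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The noncommutative Carleson problem]{A noncommutative Carleson theorem via bilinear Schur multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The norm of a bilinear Schur multiplier is governed by the noncommutative maximal function of its slices. We show that the multiplier given by the half-space $i+j+k\le0$ is bounded on noncommutative $L^p$-spaces for an open hexagon of exponents, and deduce Carleson's theorem for operator-valued Fourier series. Namely, if $3/2<p<\infty$ and $x\in L^p$ is self-adjoint, then there is $a\in L^p$ with $\|a\|_p\le c_p\|x\|_p$ such that all partial Fourier sums of $x$ satisfy
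$$-a\le S_nx\le a,$$
and $S_nx\to x$ bilaterally almost uniformly. The same holds for cubic partial sums on quantum tori. We also bound the bilinear and triangular Hilbert transforms of Schatten class valued functions.
\end{abstract}

\section{Introduction}

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $L^p=L^p(\M,\tau)$. Suppose that the circle acts on $\M$ by a weak$^*$ continuous group $(\sigma_z)_{z\in\mathbb T}$ of trace preserving automorphisms. For $x\in L^p$ put
$$
\widehat x(m)=\int_{\mathbb T}z^{-m}\sigma_z(x)\,dz,\qquad S_nx=\sum_{|m|\le n}\widehat x(m).
$$
In the model case $\M=L^\infty(\mathbb T)\overline\otimes B(\ell^2)$, these are the partial Fourier sums of a function with values in the Schatten class $\mathcal S^p$.

In 1966, L. Carleson \cite{Car} proved that $S_nx\to x$ almost everywhere for scalar functions $x\in L^2(\mathbb T)$. R. Hunt \cite{Hunt} showed that $\sup_n|S_nx|\in L^p$ whenever $x\in L^p(\mathbb T)$ and $1<p<\infty$. Other proofs are due to C. Fefferman \cite{F73} and to M. Lacey and C. Thiele \cite{LT}.

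A sequence of operators has no pointwise supremum. Following G. Pisier \cite{Pis} and M. Junge \cite{Junge}, one asks instead for a single operator dominating the whole sequence. Almost everywhere convergence is replaced by Egorov's property: $x_n\to x$ \emph{bilaterally almost uniformly} if there are projections $e$ with $\tau(1-e)$ arbitrarily small and $\|e(x_n-x)e\|_\infty\to0$. The convergence is \emph{almost uniform} if one can achieve $\|(x_n-x)e\|_\infty\to0$.

Results of this kind were obtained for Fej\'er, Poisson and Bochner--Riesz means by Z. Chen, Q. Xu and Z. Yin \cite{CXY}, and for many further summation methods, including lacunary partial sums, by G. Hong, S. Wang and X. Wang \cite{HWW}. For the full sequence, T. Hyt\"onen and M. Lacey \cite{HL} controlled the scalar function $\sup_n\|S_nx(z)\|_{\mathcal S^p}$ in the model case. That estimate does not provide a dominating operator. As far as we know, the following question has not been answered for any finite $p$.

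\bigskip\noindent
{\bf The noncommutative Carleson problem.}
{\it Let $x=x^*\in L^2$, or more generally $x=x^*\in L^p$. Is there an operator $a$ in the same space such that $-a\le S_nx\le a$ for all $n$? Does $S_nx$ converge to $x$ bilaterally almost uniformly?}
\bigskip

We show that both answers are positive for $p=2$, and indeed for all $3/2<p<\infty$ (Theorem \ref{carleson}). For $p>2$ the convergence is almost uniform. The range $1<p\le3/2$ is not settled here. The scalar Carleson theorem is not used.

Our starting point is the formula of C. Coine, C. Le Merdy, D. Potapov, F. Sukochev and A. Tomskova \cite{CLPST}: the norm of a bilinear Schur multiplier $\mathcal S^2\times\mathcal S^2\to\mathcal S^1$ is the supremum of the norms of its slices on $\mathcal S^\infty$. They used one bad slice to produce a bad bilinear multiplier. We go in the opposite direction. For finite $p$ the supremum becomes a maximal function, so one bilinear estimate controls all slices simultaneously. The slices of the half-space $i+j+k\le0$ are the shifted triangular truncations, which are the matrix form of partial Fourier sums. The main work is therefore to bound this multiplier (Theorem \ref{main}).

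That bound also applies to the triangular Hilbert transform, studied in \cite{DT,KTZ}. A recent preprint \cite{OAI}, which we cite from memory, bounds the scalar transform at the exponents $(3,3,3)$ by means of a matrix energy that telescopes across scales. That idea, and the earlier telescoping arguments of V. Kova\v c \cite{Kov}, suggested our approach, although no result of these papers is used. Corollary \ref{tht} covers an open hexagon of exponents around $(3,3,3)$ and allows matrix values. The same hexagon occurs in X. Li's uniform bounds for the scalar bilinear Hilbert transform \cite{Li}. Our organization by levels follows the pattern of \cite{LT}, and the removal of exceptional sets follows that of \cite{MTT}.

Section \ref{slices} relates slices to maximal functions. Section \ref{fields} contains two stopping time constructions and two telescoping estimates. They are combined in Section \ref{trunc} to bound the half-space multiplier, and the problem is answered in Section \ref{answer}.

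\section{Bilinear Schur multipliers and maximal functions}\label{slices}

We refer to \cite{PX} for noncommutative $L^p$-spaces. We write $e^\perp=1-e$, and we let $\mathcal F$ be the ideal of elements of $\M$ whose support has finite trace. The symbol ${\rm const}$ denotes absolute constants. For a finite row $B=(b_l)$ and a finite column $C=(c_l)$, we have
$$
\|B\|_q=\Big\|\Big(\sum_lb_lb_l^*\Big)^{1/2}\Big\|_q,\qquad
\|C\|_q=\Big\|\Big(\sum_lc_l^*c_l\Big)^{1/2}\Big\|_q .
$$

Let $M=\{m_{ikj}\}$ be a bilinear Schur multiplier with slices $M(k)=\{m_{ikj}\}_{i,j}$. If $b_k$ are the columns of $B$ and $c_k$ are the rows of $C$, then
$$
{\rm Tr}\big(A\,M(B,C)\big)=\sum_k{\rm Tr}\big([{}^tM(k)](A)\,b_kc_k\big).
$$
The next statement computes the supremum of such expressions when slices may be repeated. At $p=\infty$ its left-hand side would be $\max_k\|x_k\|_\infty$, as in the formula of \cite{CLPST}. For finite $p$ it is a form of the duality in \cite{Junge}.

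\begin{theorem}\label{slice}
Let $1<p<\infty$ and let $x_1,\dots,x_n\in L^p$ be self-adjoint. Then
$$
\min\{\|a\|_p:\ -a\le x_k\le a\text{ for all }k\}=\sup\Big|\sum_l\tau(x_{k(l)}b_lc_l)\Big|,
$$
where the supremum runs over all finite sequences $k(l)$ and all rows and columns with $\|B\|_{2p'}\le 1$, $\|C\|_{2p'}\le1$.
\end{theorem}

\begin{proof}
If $-a\le x_k\le a$, then $x_k=a^{1/2}z_ka^{1/2}$ with $\|z_k\|_\infty\le1$. Hence the sum is at most $\|a^{1/2}B\|_2\|Ca^{1/2}\|_2\le\|a\|_p$.

Conversely, let $s$ be the supremum, and list the elements $\pm x_k$ as $x'_1,\dots,x'_{2n}$. The set of tuples $(a-h_l)_{l\le 2n}$ with $a=a^*$, $\|a\|_p\le s$ and $h_l\ge0$ is convex and weakly closed. If it does not contain $(x_l')$, separation gives $y_l\ge0$ in $L^{p'}$ such that
$$\sum_l\tau(x_l'y_l)>s\Big\|\sum_ly_l\Big\|_{p'}.$$
Taking $b_l=\pm y_l^{1/2}$ and $c_l=y_l^{1/2}$ contradicts the definition of $s$.
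\end{proof}

A \emph{resolution} is a family $F=(F_j)_{j\in\mathbb Z}$ of pairwise orthogonal projections in $\M$ with sum $1$, only finitely many of which are nonzero. We put $F_J=\sum_{j\in J}F_j$. We need the following version of Cuculescu's construction \cite{Cuc}.

\begin{lemma}\label{cuc}
Let $\mathcal J$ be a finite family of subsets of $\mathbb Z$, any two of which are disjoint or nested. Let $W\in\mathcal F$ and $\eps>0$. There are projections $e_J\le F_J$, increasing with $J\in\mathcal J$, such that
$$\|W(F_J-e_J)\|_\infty\le\eps,\qquad \tau\Big(\bigvee_Je_J\Big)\le\eps^{-2}\|W\|_2^2.$$
\end{lemma}

\begin{proof}
By induction on inclusion, put $P_J=F_J-\sum_{J'\subsetneq J}p_{J'}$ and $p_J=\chi_{(\eps,\infty)}(|WP_J|)\le P_J$. The $p_J$ are pairwise orthogonal and $\eps^2\tau(p_J)\le\|Wp_J\|_2^2$. Take $e_J=\sum_{J'\subset J}p_{J'}$.
\end{proof}

\section{Fields associated with three resolutions}\label{fields}

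Throughout Sections \ref{fields} and \ref{trunc} we fix resolutions $E,F,G$ and study the form
\begin{equation}\label{form}
\Lambda(A,B,C)=\sum_{i+j+k\le0}\tau(E_iAF_jBG_kC).
\end{equation}
The situation is invariant under simultaneous cyclic permutation of $(A,B,C)$ and $(E,F,G)$.

\subsection{Dyadic cubes and fields}
Choose $L\ge1$ so that all nonzero projections have indices in $I_0=[-2^L,2^L)\cap\mathbb Z$. Dyadic intervals are obtained from $I_0$ by repeated halving. Dyadic squares and cubes are products of dyadic intervals of equal length.

Let $\mathcal T$ be the set of dyadic cubes that meet both $H=\{i+j+k\le0\}$ and its complement. It contains $Q_0=I_0^3$ and is stable under taking parents. Let $\mathcal W$ be the set of children of cubes of $\mathcal T$ that are not in $\mathcal T$. These cubes partition $Q_0$. The set $\mathcal W_+$ of those contained in $H$ consists of the maximal dyadic cubes in $H$.

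If a cube of side $s$ belongs to $\mathcal T$, then $s\ge2$ and the coordinates of its lowest corner have sum in $(-3s,0]$. Consequently,
\begin{equation}\label{three}
\text{any two sides of a cube of $\mathcal T$ leave at most three choices for the third.}
\end{equation}
For any function $D$ on dyadic cubes we have the telescoping identity
\begin{equation}\label{tel}
\sum_{Q\in\mathcal W}D(Q)=D(Q_0)+\sum_{Q\in\mathcal T}\Big(\sum_{Q'\text{ child of }Q}D(Q')-D(Q)\Big).
\end{equation}

A \emph{field} is a family $u=(u_R)$ in $\mathcal F$ indexed by the dyadic squares. Let $\tilde u_R$ be the sum of $u_{R'}$ over the four children $R'$ of $R$, with $\tilde u_R=0$ for unit squares, and let $\partial u_R=u_R-\tilde u_R$. Then $u_R=\sum_{R'\subset R}\partial u_{R'}$, the sum being over all dyadic subsquares. We put
$$
[u]_\infty=\max_R\|u_R\|_\infty,\qquad[u]_1=\sum_R\|\partial u_R\|_1,
$$
and we let $[u]_1'$ be the latter sum with the unit squares omitted. For $W\in\M$, the fields $Wu$ and $uW$ are defined termwise.

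A triple of fields $(u,v,w)$ is \emph{adapted} if
$$
u_{I\times J}\in E_I\M F_J,\qquad v_{J\times K}\in F_J\M G_K,\qquad w_{K\times I}\in G_K\M E_I .
$$
We use the same word for each of the three fields. For $Q=I\times J\times K$ we denote these elements by $u_Q,v_Q,w_Q$, and we set
$$\Lambda(u,v,w)=\sum_{Q\in\mathcal W_+}\tau(u_Qv_Qw_Q).$$
We identify $A\in\mathcal F$ with the field $A_{I\times J}=E_IAF_J$, and likewise for $B$ and $C$. This agrees with \eqref{form}. Note that $[A]_1'=0$, so $[a]_1'\le[A-a]_1$ for every field $a$.

\subsection{Two stopping time constructions}

The first lemma approximates the blocks of an operator by a field with few increments. It also preserves the smallness of the blocks after multiplication by a given $W$.

\begin{lemma}\label{size}
Let $B,W\in\mathcal F$ and $\beta,\eps>0$. Assume that $\|WF_JB\|_\infty\le\eps$ for all dyadic $J$. Then there is an adapted field $b$ such that $v=B-b$ satisfies
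$$
[b]_\infty\le\beta,\qquad[v]_1\le\frac{2\|B\|_2^2}{\beta},\qquad
[Wv]_\infty\le3\eps,\qquad[Wv]_1\le\frac{26\,\eps\|B\|_2^2}{\beta^2}.
$$
If $\beta\ge\|B\|_\infty$, we may take $b=B$.
\end{lemma}

\begin{proof}
We define $b_R$, and with it $h_R=W(B_R-b_R)$, from small squares to large ones. Let $s_R=B_R$ for a unit square and $s_R=\tilde b_R$ otherwise, so that $W(B_R-s_R)=\tilde h_R$. Put
$$
e_R=\chi_{(\beta,\infty)}(|s_R|),\qquad h'_R=W(B_R-s_Re_R^\perp),\qquad f_R=\chi_{(2\eps,\infty)}(|h_R'|),
$$
and $b_R=s_Re_R^\perp f_R^\perp$. For $R=J\times K$ we have $e_R,f_R\le G_K$. Thus $b$ is adapted, and $[b]_\infty\le\beta$.

The blocks attached to different children are orthogonal in $L^2$, and $\|b_R\|_2^2\le\|s_R\|_2^2-\|s_Re_R\|_2^2$. Summing over $R$ gives $\sum_R\|s_Re_R\|_2^2\le\|B\|_2^2$. Therefore
$$
\sum_R\|s_Re_R\|_1\le\|B\|_2^2/\beta,\qquad\sum_R\tau(e_R)\le\|B\|_2^2/\beta^2 .
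$$
Next we have
$$h_R'=\tilde h_Re_R^\perp+WB_Re_R,\qquad h_R=h_R'f_R^\perp+WB_Rf_R.$$
Hence $\|h_R\|_\infty\le3\eps$. Since $\|h'_Rf_R^\perp\|_1\le\|h'_R\|_1-2\eps\tau(f_R)$, we also get
$$
\|h_R\|_1\le\sum_{R'\text{ child of }R}\|h_{R'}\|_1+\eps\tau(e_R)-\eps\tau(f_R).
$$
Summing over $R$ gives $\sum_R\tau(f_R)\le\sum_R\tau(e_R)$. Finally,
$$\partial v_R=s_Re_R+s_Re_R^\perp f_R,\qquad \|s_Re_R^\perp\|_\infty\le\beta,\qquad\|Ws_R\|_\infty\le13\eps.$$
The bounds on $[v]_1$ and $[Wv]_1$ follow. The last assertion is clear.
\end{proof}

The second lemma dominates a field by positive fields. A \emph{weight} is a family $(X_R)$ of positive invertible elements of $\M$ which increases with $R$. Its value at $I_0^2$ is denoted by $X$.

\begin{lemma}\label{dom}
Let $(X_R)$ and $(Y_R)$ be weights, and let $u$ be a field such that
\begin{equation}\label{hyp}
\max_R\|X_R^{-1/2}u_RY_R^{-1/2}\|_\infty\le1,\qquad\sum_R\|X_R^{-1/2}\partial u_R\,Y_R^{-1/2}\|_1\le t.
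\end{equation}
Then there are fields $x,y$ with
\begin{equation}\label{pos}
\begin{pmatrix}x_R&u_R\\u_R^*&y_R\end{pmatrix}\ge0\qquad\text{for all }R,
\end{equation}
such that $x^\flat=X^{-1/2}xX^{-1/2}$ and $y^\flat=Y^{-1/2}yY^{-1/2}$ satisfy
$$[x^\flat]_\infty\le6,\qquad[y^\flat]_\infty\le6,\qquad[x^\flat]_1+[y^\flat]_1\le8t.$$
Suppose further that $u$ is adapted and that $X_{I\times J}$, $Y_{I\times J}$ commute with $E_I$, $F_J$ respectively. Then $x_{I\times J}\in E_I\M E_I$ and $y_{I\times J}\in F_J\M F_J$.
\end{lemma}

\begin{proof}
Assume that $x$ and $y$ have been defined on the children of $R$. Put
$$g=X_R^{-1/2}u_RY_R^{-1/2},\qquad d_R=X_R^{-1/2}\partial u_R\,Y_R^{-1/2},$$
$$
x^0=X_R^{-1/2}\tilde x_RX_R^{-1/2}+|d_R^*|,\qquad y^0=Y_R^{-1/2}\tilde y_RY_R^{-1/2}+|d_R| .
$$
For every $d$ we have $\left(\begin{smallmatrix}|d^*|&d\\d^*&|d|\end{smallmatrix}\right)\ge0$. Hence $\left(\begin{smallmatrix}x^0&g\\g^*&y^0\end{smallmatrix}\right)\ge0$. Let
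$$e=\chi_{(4,\infty)}(x^0),\qquad f=\chi_{(4,\infty)}(y^0),\qquad h=g-e^\perp gf^\perp,$$
and define
$$
x_R=X_R^{1/2}(x^0e^\perp+|h^*|)X_R^{1/2},\qquad y_R=Y_R^{1/2}(y^0f^\perp+|h|)Y_R^{1/2}.
$$
Compressing the previous matrix by $e^\perp\oplus f^\perp$ and adding the matrix associated with $h$, we obtain \eqref{pos}. Since $\|h\|_\infty\le2$, we have $x_R\le6X_R\le 6X$ and $y_R\le6Y_R\le 6Y$.

Let $r_R=\tau(x^0e)+\tau(y^0f)$. Then $\|h\|_1\le\tau(e)+\tau(f)\le r_R/4$. Consider $\pi_R=\tau(X_R^{-1}x_R)+\tau(Y_R^{-1}y_R)\ge0$. The inverses of the weights decrease with $R$, so
$$
\pi_R\le\sum_{R'\text{ child of }R}\pi_{R'}+2\|d_R\|_1-r_R/2 .
$$
Thus $\sum_Rr_R\le4t$. Moreover $X_R^{-1/2}\partial x_RX_R^{-1/2}=|d_R^*|-x^0e+|h^*|$ and $\|X^{-1/2}X_R^{1/2}\|_\infty\le1$, and similarly for $y$. This gives
$$[x^\flat]_1+[y^\flat]_1\le\sum_R\Big(2\|d_R\|_1+\frac32r_R\Big)\le8t.$$
The assertion about supports follows by induction from the construction.
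\end{proof}

\subsection{Two telescoping estimates}

\begin{lemma}\label{tri}
Let $(u,v,w)$ be adapted. Assume that $u$ satisfies \eqref{hyp}, with weights commuting with the resolutions as in Lemma \ref{dom}, and that
$$
[Y^{1/2}v]_\infty\le1,\quad[wX^{1/2}]_\infty\le1,\quad[Y^{1/2}v]_1'\le t,\quad[wX^{1/2}]_1'\le t.
$$
Then $\sum_{Q\in\mathcal W}|\tau(u_Qv_Qw_Q)|\le\cst t$.
\end{lemma}

\begin{proof}
Take $x,y$ from Lemma \ref{dom}. By \eqref{pos},
$$
2|\tau(u_Qv_Qw_Q)|\le\tau(x_{I\times J}\,w_Q^*w_Q)+\tau(y_{I\times J}\,v_Qv_Q^*).
$$
The two terms are treated in the same way, so let $D(Q)$ be the second one.

Let $Q=I\times J\times K\in\mathcal T$, and let $I',J',J'',K'$ run over the halves of its sides. Since the $G_{K'}$ are orthogonal,
$$\tilde v_Q\tilde v_Q^*=\sum_{J',J'',K'}v_{J'\times K'}v_{J''\times K'}^*.$$
Each $y_{I'\times J'}$ lies in $F_{J'}\M F_{J'}$, so only the terms with matching halves of $J$ survive in the trace. Hence
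$$
\sum_{Q'\text{ child of }Q}D(Q')=\tau(\tilde y_{I\times J}\,\tilde v_Q\tilde v_Q^*).
$$
Write $y=Y^{1/2}y^\flat Y^{1/2}$. As $\|Y^{1/2}\tilde v_Q\|_\infty\le4$, the last trace differs from $D(Q)$ by at most
$$16\|\partial y^\flat_{I\times J}\|_1+30\|Y^{1/2}\partial v_{J\times K}\|_1.$$
By \eqref{three}, each square occurs at most three times, and no unit square occurs. Also $D(Q_0)\le[y^\flat]_1$. Now apply \eqref{tel}.
\end{proof}

\begin{lemma}\label{bi}
Let $v,w$ be fields, not necessarily adapted, with $[v]_\infty,[w]_\infty\le1$ and $[v]_1,[w]_1\le t$. Then
$$\sum_{I\times J\times K\in\mathcal W}|\tau(v_{J\times K}w_{K\times I})|\le\cst t.$$
\end{lemma}

\begin{proof}
Lemma \ref{dom} with weights $1$ gives fields $x,y$ for $v$ and $x',y'$ for $w$. For $|\lambda|=1$, the product of the positive matrices $\left(\begin{smallmatrix}x&v\\v^*&y\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}y'&\bar\lambda w^*\\\lambda w&x'\end{smallmatrix}\right)$ has nonnegative trace. Hence
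$$2|\tau(v_{J\times K}w_{K\times I})|\le\tau(x_{J\times K}y'_{K\times I})+\tau(y_{J\times K}x'_{K\times I}).$$
Let $D(Q)$ be the first term on the right. By positivity, its sum over the children of $Q$ is at most
$$
\tau(\tilde x_{J\times K}\tilde y'_{K\times I})\le D(Q)+24\|\partial x_{J\times K}\|_1+6\|\partial y'_{K\times I}\|_1 .
$$
Since $D(Q_0)\le6[x]_1$, we conclude by \eqref{three} and \eqref{tel}. The second term is similar.
\end{proof}

\section{The half-space multiplier}\label{trunc}

We say that $(A,B,C)$ has \emph{size} $N=(N_1,N_2,N_3)\in(0,\infty)^3$ if $A,B,C$ are contractions whose supports have trace at most $N_1,N_2,N_3$ respectively. We put
$$
\rho=\frac{\max_iN_i}{\min_iN_i},\qquad\ell=1+\log_2\rho,\qquad\alpha_i(t)=\min\{1,(N_i/t)^{1/2}\}.
$$
A \emph{$t$-approximant} of $A$ is an adapted field $a$ with
$$[a]_\infty\le\alpha_1(t),\qquad[A-a]_1\le2t\alpha_1(t).$$
Approximants of $B$ and $C$ are defined with $\alpha_2$ and $\alpha_3$. They exist for every $t>0$, by Lemma \ref{size} with $W=0$ and $\beta=(N_i/t)^{1/2}$.

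\begin{lemma}\label{tail}
Let $(A,B,C)$ have size $N$, and let $a,b,c$ be $t$-approximants. Then, with $t_n=2^nt$,
$$
|\Lambda(a,b,c)|\le\cst\sum_{n\ge0}t_n\,\alpha_1(t_n)\alpha_2(t_n)\alpha_3(t_n)\le\cst(N_1N_2N_3/t)^{1/2}.
$$
\end{lemma}

\begin{proof}
Choose $t_n$-approximants $a^n,b^n,c^n$, starting with the given ones for $n=0$. The difference $\Lambda(a^n,b^n,c^n)-\Lambda(a^{n+1},b^{n+1},c^{n+1})$ equals
$$
\Lambda(a^n-a^{n+1},b^n,c^n)+\Lambda(a^{n+1},b^n-b^{n+1},c^n)+\Lambda(a^{n+1},b^{n+1},c^n-c^{n+1}).
$$
We have $[a^n-a^{n+1}]_\infty\le2\alpha_1(t_n)$ and $[a^n-a^{n+1}]_1\le6t_n\alpha_1(t_n)$. Also $[a^n]_1'\le2t_n\alpha_1(t_n)$, and the same holds for the other fields. We normalize and apply Lemma \ref{tri} with weights $1$, after a cyclic permutation when needed. Each of the three terms is then at most $\cst t_n\prod_i\alpha_i(t_n)$.

Finally $\|a^n_R\|_1=O(2^{n/2})$ and $[b^n]_\infty[c^n]_\infty=O(2^{-n})$. Since $\mathcal W$ is finite, $\Lambda(a^n,b^n,c^n)\to0$. This proves the first inequality, and the second is a geometric series.
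\end{proof}

\begin{corollary}\label{local}
If $(A,B,C)$ has size $N$ and $i\ne j$, then
$$|\Lambda(A,B,C)|\le\cst\ell\,(N_iN_j)^{1/2}.$$
\end{corollary}

\begin{proof}
For $t=\min_kN_k$, the operators are their own $t$-approximants. Each term of the series in Lemma \ref{tail} is at most $(N_iN_j)^{1/2}$, and at most $\ell$ terms have $t_n\le\max_kN_k$. The remaining terms add up to at most $\cst(N_1N_2N_3/\max_kN_k)^{1/2}\le\cst(N_iN_j)^{1/2}$.
\end{proof}

This corollary suffices when all three exponents exceed $2$. The next two lemmas allow one exponent to go below $2$.

\begin{lemma}\label{weight}
Let $V\in\mathcal F$ be a contraction and let $\nu>0$. Let $m\ge0$ be the least integer with $2^{-m}\le\nu$. There are operators $Y_J\ge\nu^2$, increasing with the dyadic interval $J$, such that $Y_J-\nu^2\in F_J\mathcal FF_J$ and
$$
F_JV^*VF_J\le2Y_J,\qquad\tau(Y_{I_0}-\nu^2)\le6m^2\|V\|_2^2 .
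$$
\end{lemma}

\begin{proof}
For $1\le s\le m$, let $e_J^s$ be given by Lemma \ref{cuc} for $V$, the dyadic intervals and $\eps=2^{-s}$. Put $f_J^0=0$ and $f_J^s=e_J^1\vee\dots\vee e_J^s$. Then $\|V(F_J-f_J^s)\|_\infty\le2^{-s}$ and $\tau(f^s_{I_0})\le\frac43\,4^s\|V\|_2^2$. For every vector $\zeta$,
$$
\|VF_J\zeta\|\le\sum_{s<m}2^{-s}\|(f_J^{s+1}-f_J^s)\zeta\|+\nu\|\zeta\| .
$$
By the Cauchy--Schwarz inequality, $Y_J=\nu^2+m\sum_{0\le s<m}4^{-s}f_J^{s+1}$ has the required properties.
\end{proof}

\begin{lemma}\label{below}
Let $(A,B,C)$ have size $N$, and let $0<\kappa<1$. There are projections $e,e'$ with $\tau(e)\le\kappa N_2$ and $\tau(e')\le\kappa N_3$ such that
$$
|\Lambda(A,e^\perp B,Ce'^\perp)|\le\cst\kappa^{-1}\ell^2\,N_1^{2/3}(N_2N_3)^{1/6}.
$$
\end{lemma}

\begin{proof}
Write $A=UV$, where $U=A$ and $V$ is the right support of $A$. Set
$$
t=\frac{(N_2N_3)^{2/3}}{N_1^{1/3}},\qquad\nu=\frac{(N_1t)^{1/2}}{N_2},\qquad\nu'=\frac{(N_1t)^{1/2}}{N_3},
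$$
$$
\eps=\ell\Big(\frac{7N_1}{\kappa N_2}\Big)^{1/2},\qquad\eps'=\ell\Big(\frac{7N_1}{\kappa N_3}\Big)^{1/2}.
$$
Then $\nu,\nu'\ge\rho^{-1}$, and
\begin{equation}\label{num}
\nu\nu'=(N_1/t)^{1/2},\qquad\nu(N_2/t)^{1/2}\le\eps,\qquad\nu'(N_3/t)^{1/2}\le\eps'.
\end{equation}
Both $\eps\eps't$ and $(N_1N_2N_3/t)^{1/2}$ are at most $7\kappa^{-1}\ell^2N_1^{2/3}(N_2N_3)^{1/6}$. It is therefore enough to obtain a bound in terms of these two quantities.

\emph{Step 1: the exceptional projections.}
Lemma \ref{weight} gives $(Y_J)$ for $V,F,\nu$ and $(X_I)$ for $U^*,E,\nu'$. In both cases $m\le\ell$. Let $X=X_{I_0}$, $Y=Y_{I_0}$ and
$$
W=(Y-\nu^2+V^*V)^{1/2},\qquad W'=(X-\nu'^2+UU^*)^{1/2}.
$$
Then $\|W\|_2^2$ and $\|W'\|_2^2$ are at most $7\ell^2N_1$. Apply Lemma \ref{cuc} to $W,F,\eps$ and the initial segments of $I_0$, and let $e=\bigvee_Je_J$. Define $e'$ in the same way from $W',E,\eps'$. These projections have the required traces. We now rename $e^\perp B$ and $Ce'^\perp$ as $B$ and $C$. Since $F_Je^\perp=(F_J-e_J)e^\perp$, we have
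\begin{equation}\label{light}
\|WF_JB\|_\infty\le2\eps,\qquad\|CE_IW'\|_\infty\le2\eps'\qquad\text{for all intervals }I,J.
\end{equation}

\emph{Step 2: the decomposition.}
Apply Lemma \ref{size} to $B,W$ with $\beta=(N_2/t)^{1/2}$, and to $C^*,W'$ with $\beta=(N_3/t)^{1/2}$, taking adjoints afterwards. We obtain $t$-approximants $b,c$ such that $v=B-b$ and $w=C-c$ satisfy
\begin{equation}\label{vw}
[Wv]_\infty\le6\eps,\quad[Wv]_1\le52\,\eps t,\quad[wW']_\infty\le6\eps',\quad[wW']_1\le52\,\eps't.
\end{equation}
Since $V^*V\le W^2$ and $UU^*\le W'^2$, the bounds \eqref{light} and \eqref{vw} also hold with $V,U$ in place of $W,W'$. Let $a$ be any $t$-approximant of $A$, and let $u=A-a$. Then
$$
\Lambda(A,B,C)=\Lambda(A,v,C)+\Lambda(A,B,w)-\Lambda(A,v,w)+\Lambda(u,b,c)+\Lambda(a,b,c).
$$
The last term is controlled by Lemma \ref{tail}. We show that each of the others is at most $\cst\eps\eps't$.

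\emph{Step 3: the first three terms.}
Expand $v_Q$ into its increments $\partial v_R$, and fix $R=J_1\times K_1$. Consider the cubes $I\times J\times K\in\mathcal W_+$ with $R\subset J\times K$. Their sides $I$ are disjoint. The union $I_R$ of these sides is the union of all dyadic $I_1$ with $|I_1|=|J_1|$ and $I_1\times R\subset H$. Thus $I_R$ is an initial segment of $I_0$. Therefore
$$
|\Lambda(A,v,C)|=\Big|\sum_R\tau(CE_{I_R}UV\partial v_R)\Big|\le2\eps'[Vv]_1\le\cst\eps\eps't.
$$
The term $\Lambda(A,B,w)$ is symmetric to this one. Since $v$ and $w$ are adapted, $\tau(A_Qv_Qw_Q)=\tau\big((Vv_Q)(w_QU)\big)$. Hence Lemma \ref{bi} and \eqref{vw} give $|\Lambda(A,v,w)|\le\cst\eps\eps't$.

\emph{Step 4: the fourth term.}
We use the weights $X_{I\times J}=X_I$ and $Y_{I\times J}=Y_J$. By Lemma \ref{weight},
$$\|X_I^{-1/2}E_IUVF_JY_J^{-1/2}\|_\infty\le2.$$
By \eqref{num}, we have $[a]_\infty\le\nu\nu'$ and $[u]_1\le2t\nu\nu'$. As $X_I\ge\nu'^2$ and $Y_J\ge\nu^2$, the field $u/3$ satisfies \eqref{hyp}.

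Next, $Y\le\nu^2+W^2$ implies $\|Y^{1/2}z\|_r\le\nu\|z\|_r+\|Wz\|_r$ for $r=1,\infty$. Together with \eqref{num}, \eqref{light} and \eqref{vw}, this yields
$$
[Y^{1/2}b]_\infty\le9\eps,\qquad[Y^{1/2}b]_1'\le\nu[v]_1+[Wv]_1\le54\,\eps t.
$$
The field $cX^{1/2}$ satisfies the same bounds with $\eps'$. Lemma \ref{tri} now gives $|\Lambda(u,b,c)|\le\cst\eps\eps't$.
\end{proof}

We can now prove the central estimate.

\begin{theorem}\label{main}
Let $1<p_1,p_2,p_3<\infty$ satisfy
\begin{equation}\label{hex}
\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1,\qquad\Big|\frac1{p_i}-\frac1{p_j}\Big|<\frac12\quad\text{for all }i,j.
\end{equation}
There is a constant $K_0$, depending only on the exponents, such that for every $(\M,\tau)$, all resolutions $E,F,G$ and all $A\in L^{p_1}$, $B\in L^{p_2}$, $C\in L^{p_3}$,
$$
\Big|\sum_{i+j+k\le0}\tau(E_iAF_jBG_kC)\Big|\le K_0\|A\|_{p_1}\|B\|_{p_2}\|C\|_{p_3}.
$$
\end{theorem}

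\begin{proof}
For $\theta\in\mathbb R^3$ write $N^\theta=N_1^{\theta_1}N_2^{\theta_2}N_3^{\theta_3}$. Let $\mathcal K$ be the convex hull of
$$
(\tfrac12,\tfrac12,0),\qquad(\tfrac12,0,\tfrac12),\qquad(0,\tfrac12,\tfrac12),\qquad(\tfrac23,\tfrac16,\tfrac16).
$$
Its interior in the plane $\sum_i\theta_i=1$ is given by $\theta_j<\frac12$ and $\theta_1-\theta_j<\frac12$ for $j=2,3$. After a cyclic permutation we may assume that $p_1$ is the smallest exponent. Then $(1/p_1,1/p_2,1/p_3)$ is an interior point.

Let $\theta$ be any interior point. For small $\delta>0$, the six points obtained by increasing one coordinate of $\theta$ by $\delta$ and decreasing another by $\delta$ are still interior. For each $N$, one of them, say $\theta'$, satisfies
\begin{equation}\label{move}
N^{\theta'}=N^\theta\rho^{-\delta}.
\end{equation}
The minimum of $N^\omega$ over the vertices $\omega$ of $\mathcal K$ is at most $N^{\theta'}$, and $\ell^2\rho^{-\delta}$ is bounded. Thus Corollary \ref{local} and Lemma \ref{below} give, for each triple of size $N$,
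$$|\Lambda(A,e^\perp B,Ce'^\perp)|\le c_\theta\,\kappa^{-1}N^\theta .$$

Let $\Gamma$ be the supremum of $|\Lambda(A,B,C)|/N^\theta$ over all $N$ and all triples of size $N$. It is finite by H\"older's inequality, because \eqref{form} has finitely many nonzero terms. We have
$$
\Lambda(A,B,C)=\Lambda(A,e^\perp B,Ce'^\perp)+\Lambda(A,eB,C)+\Lambda(A,e^\perp B,Ce').
$$
The last two triples have sizes $(N_1,\kappa N_2,N_3)$ and $(N_1,N_2,\kappa N_3)$. Hence
$$\Gamma\le c_\theta\kappa^{-1}+(\kappa^{\theta_2}+\kappa^{\theta_3})\Gamma.$$
Choosing $\kappa$ small, we see that $\Gamma$ is bounded in terms of $\theta$ alone.

Now let $\theta_i=1/p_i$. Applying this bound at the six neighbouring points and using \eqref{move}, we get
\begin{equation}\label{restricted}
|\Lambda(A,B,C)|\le c'_\theta N^\theta\rho^{-\delta}\qquad\text{for all triples of size }N.
\end{equation}
For arbitrary $A\in\mathcal F$, let $\mu_n$ be its generalized singular number at $2^n$, $n\in\mathbb Z$, and let $A_n=A\chi_{(\mu_{n+1},\mu_n]}(|A|)$. Then $A=\sum_nA_n$ in $L^{p_1}$, $\|A_n\|_\infty\le\mu_n$, and the support of $A_n$ has trace at most $2^{n+1}$. The sequence $\lambda^1_n=2^{n/p_1}\mu_n$ has $\ell^{p_1}$-norm at most $2\|A\|_{p_1}$. Decompose $B,C\in\mathcal F$ in the same way. By \eqref{restricted},
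$$
|\Lambda(A,B,C)|\le2c_\theta'\sum_{r,s\in\mathbb Z}2^{-\delta\max(|r|,|s|)}\sum_{n\in\mathbb Z}\lambda^1_n\lambda^2_{n+r}\lambda^3_{n+s}.
$$
H\"older's inequality in $n$ and the density of $\mathcal F$ complete the proof.
\end{proof}

\section{Answering the noncommutative Carleson problem}\label{answer}

We pass from Schur multipliers to Fourier series by the usual transference through Toeplitz matrices (see \cite{NR,CKV}). Let $\mathbb T^d$ act on $\M$ by a weak$^*$ continuous group of trace preserving automorphisms, and define $\widehat x(m)$ for $m\in\mathbb Z^d$ as before. We call $x\in L^1\cap\M$ a \emph{polynomial} if only finitely many $\widehat x(m)$ are nonzero. By Fej\'er summation, polynomials are dense in $L^p$ for $p<\infty$.

\begin{lemma}\label{transfer}
Assume \eqref{hex}. Let $\xi,\eta\in\mathbb Z^d$ and $k(1),\dots,k(n)\in\mathbb Z$. Let $x$ be a polynomial, and let $B=(b_l)_{l\le n}$ and $C=(c_l)_{l\le n}$ be a row and a column with entries in $L^1\cap\M$. Then
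$$
\Big|\sum_l\ \sum_{\xi\cdot m+\eta\cdot m'\le k(l)}\tau\big(\widehat x(m)\widehat b_l(m')c_l\big)\Big|\le K_0\|x\|_{p_1}\|B\|_{p_2}\|C\|_{p_3}.
$$
\end{lemma}

\begin{proof}
Let $\Delta=\{1,\dots,D\}^d$, and equip the matrix algebra $M_\Delta$ with its normalized trace. Equip $M_n$ with its usual trace, and let $\mathbb T^d$ act trivially on it. The map $\Phi(y)=\{\widehat y(i-j)\}_{i,j\in\Delta}$ from $M_n\otimes\M$ to $M_\Delta\otimes M_n\otimes\M$ is unital, completely positive and trace preserving. Hence it is contractive on every $L^p$.

Apply Theorem \ref{main} to the images under $\Phi$ of
$$e_{11}\otimes x,\qquad\sum_le_{1l}\otimes b_l,\qquad\sum_le_{l1}\otimes c_l.$$
For $E$, $F$ and $G$ take the spectral projections of the diagonal operators whose entries at $(i,l)$ are $\xi\cdot i$, $(\eta-\xi)\cdot i$ and $-\eta\cdot i-k(l)$ respectively. The form \eqref{form} becomes
$$
\sum_l\ \sum_{\xi\cdot m+\eta\cdot m'\le k(l)}\omega_D(m,m')\,\tau\big(\widehat x(m)\widehat b_l(m')\widehat c_l(-m-m')\big),
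$$
where $\omega_D(m,m')$ is the proportion of $j\in\Delta$ such that $j+m\in\Delta$ and $j-m'\in\Delta$. Only finitely many $m$ occur, and $b_l,c_l\in L^2$. So the series without the factors $\omega_D$ converges absolutely. By invariance of the trace, $\widehat c_l(-m-m')$ may be replaced by $c_l$. Since $\omega_D\to1$ as $D\to\infty$, the result follows.
\end{proof}

We return to the circle action of the introduction.

\begin{theorem}\label{carleson}
There are constants $c_p$, depending only on $p$, with the following properties.
\begin{itemize}
\item[$(i)$] If $3/2<p<\infty$ and $x=x^*\in L^p$, there is $a\ge0$ with $\|a\|_p\le c_p\|x\|_p$ and
$$-a\le S_nx\le a\qquad\text{for all }n\ge0.$$
For every $x\in L^p$, $S_nx\to x$ bilaterally almost uniformly.
\item[$(ii)$] If $2<p<\infty$ and $x\in L^p$, there is $a\ge0$ with $\|a\|_p\le c_p\|x\|_p$ and
$$|S_nx|^2\le a^2\qquad\text{for all }n\ge0.$$
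Moreover $S_nx\to x$ almost uniformly.
\end{itemize}
\end{theorem}

\begin{proof}
Use Lemma \ref{transfer} with $d=1$, $\xi=1$ and $\eta=0$, first for $k(l)=n(l)$ and then for $k(l)=-n(l)-1$. Under \eqref{hex}, subtraction gives
\begin{equation}\label{lin}
\Big|\sum_l\tau\big(S_{n(l)}(x)\,b_lc_l\big)\Big|\le2K_0\|x\|_{p_1}\|B\|_{p_2}\|C\|_{p_3}.
\end{equation}
The sum is finite and each $S_n$ is bounded on $L^{p_1}$. Hence \eqref{lin} extends by density to all $x,B,C$ for which the norms are finite.

$(i)$. The triple $(p,2p',2p')$ satisfies \eqref{hex} precisely when $3/2<p<\infty$. By \eqref{lin} and Theorem \ref{slice}, any finitely many of the $\pm S_nx$ have a common majorant of norm at most $2K_0\|x\|_p$. A weak cluster point of these majorants dominates all of them.

For the convergence we may assume that $x=x^*$. Choose self-adjoint polynomials $x_j$ with $\|x-x_j\|_p\le4^{-j}$. Let $a_j$ be the majorant just obtained for $x-x_j$, and put
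$$b=\sum_{j\ge1}2^j(a_j+|x-x_j|)\in L^p.$$
For each $j$ and all large $n$ we have $S_nx_j=x_j$, and hence
$$-2^{-j}b\le S_nx-x\le2^{-j}b.$$
Take $e=\chi_{[0,\lambda]}(b)$. Then $\|e(S_nx-x)e\|_\infty\to0$, and $\tau(e^\perp)\le\lambda^{-p}\|b\|_p^p$ is small for large $\lambda$.

$(ii)$. Let $q=2(p/2)'$, so that $1/p+1/q=1/2$. The triple $(p,q,2)$ satisfies \eqref{hex}. Taking the supremum over $C$ in \eqref{lin} gives
$$\sum_l\|S_{n(l)}(x)b_l\|_2^2\le4K_0^2\|x\|_p^2\|B\|_q^2.$$
By the Cauchy--Schwarz inequality,
$$
\Big|\sum_l\tau\big(|S_{n(l)}x|^2b_lc_l\big)\Big|\le4K_0^2\|x\|_p^2\|B\|_q\|C\|_q .
$$
Theorem \ref{slice} with exponent $p/2$ and weak compactness give the majorant $a^2$. Choose $x_j$ and $a_j$ as before, without requiring self-adjointness, and let
$$b=\sum_{j\ge1}4^j(a_j^2+|x-x_j|^2)\in L^{p/2}.$$
Then $|S_nx-x|^2\le2\cdot4^{-j}b$ for all large $n$. The projections $\chi_{[0,\lambda]}(b)$ give almost uniform convergence.
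\end{proof}

The next corollary applies in particular to the quantum tori of \cite{CXY}. The reduction is that of C. Fefferman \cite{F71}.

\begin{corollary}
For actions of $\mathbb T^d$, Theorem \ref{carleson} holds for the cubic partial sums $\sum_{\max_r|m_r|\le n}\widehat x(m)$, with constants depending only on $p$ and $d$.
\end{corollary}

\begin{proof}
Let $Z_r$ be the set of $m\in\mathbb Z^d$ for which $r$ is the first index maximizing $|m_r|$. Its indicator function is a polynomial in the indicator functions of the half-spaces $\{\pm m_r\pm m_s>0\}$. Each half-space multiplier is the Riesz projection of a circle action. It is bounded on $L^p$ for $1<p<\infty$, because $L^p$ is a UMD space (see \cite{PX}). Thus the multiplier $\Pi_r$ associated with $Z_r$ is bounded on $L^p$. It preserves self-adjointness, since $Z_r=-Z_r$.

The cubic partial sum equals $\sum_rS^{(r)}_n\Pi_rx$, where $S_n^{(r)}$ refers to the action of the $r$th circle. Apply Theorem \ref{carleson} to each term.
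\end{proof}

Our last application contains the bilinear Hilbert transforms ($d=1$) and the triangular Hilbert transform ($d=2$, $\xi=(1,0)$, $\eta=(0,1)$).

\begin{corollary}\label{tht}
Assume \eqref{hex}. For all $d,n\ge1$, all $\xi,\eta\in\mathbb R^d$ not both zero, and all $f,g,h\in C_c^\infty(\mathbb R^d;M_n)$,
$$
\Big|{\rm p.v.}\int_{\mathbb R}\int_{\mathbb R^d}{\rm Tr}\big(f(s+t\xi)g(s+t\eta)h(s)\big)\,ds\,\frac{dt}t\Big|
\le\cst K_0\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3},
$$
where $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^d;\mathcal S^p_n)$.
\end{corollary}

\begin{proof}
By homogeneity and continuity in $(\xi,\eta)$, we may assume that $\xi,\eta\in\mathbb Z^d$. Consider the analogous form on $\mathbb R^d/\mathbb Z^d$, with $dt/t$ replaced by $\pi\cot(\pi t)\,dt$ on $(-\frac12,\frac12)$. Its symbol is $\pi i\,{\rm sgn}(\xi\cdot m+\eta\cdot m')$. Since ${\rm sgn}\,k=1-\chi_{k\le0}-\chi_{k\le-1}$, Lemma \ref{transfer} and H\"older's inequality bound this form on trigonometric polynomials, and hence on smooth functions.

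Apply this to the periodizations of $f(\cdot/\eps)$, $g(\cdot/\eps)$ and $h(\cdot/\eps)$. For small $\eps$, the product of the three norms is $\eps^d\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3}$. The integrand vanishes unless $t$ lies within $O(\eps)$ of one of the finitely many points at which $t\xi$ and $t\eta$ both belong to $\mathbb Z^d$. The nonzero points contribute $O(\eps^{d+1})$. The contribution near $t=0$, divided by $\eps^d$, tends to the Euclidean form as $\eps\to0$.
\end{proof}

\end{document}
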